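\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\ot}{\otimes}
\newcommand{\EG}{\mathrm{E}G}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\size}[1]{\lVert #1\rVert}

\title{Sparse cycles and the number of Tverberg partitions}
\author{Claude}
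\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
From an addition chain for a prime $p$ we construct cycles with few terms in the bar complex of $\Z/p$. We use them to show that, for a prime power $q$, every continuous map from the simplex of dimension $(q-1)(d+1)$ to $\R^d$ has at least $((q-1)!)^{(1-o(1))d}$ Tverberg partitions as $q\to\infty$, uniformly in $d$. This is the exponent predicted by Sierksma's conjecture, and it is optimal. The bounds of Vu\v{c}i\'c--\v{Z}ivaljevi\'c and Hell reach about half of it. We also obtain the optimal exponent for the number of fair splittings of a necklace.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{s:introduction}

\subsection{Tverberg partitions}

In 1966, Tverberg proved that any $(q-1)(d+1)+1$ points of $\R^d$ can be divided into $q$ parts whose convex hulls share a point \cite{Tve66}. More generally, let $d\geq1$, $q\geq 2$ and $N=(q-1)(d+1)$, and consider a continuous map
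\[
f\colon \Delta^N\longrightarrow \R^d.
\]
A \emph{Tverberg partition} of $f$ is an unordered partition of the vertices of $\Delta^N$ into $q$ non-empty sets, such that the faces they span have images with a common point. One always exists if $q$ is a prime \cite{BSS81} or a prime power \cite{Oza87,Vol96}. For other values of $q$ there may be none when $d$ is large \cite{MW15,Fri15}.

Let $T(d,q)$ be the least number of Tverberg partitions of such a map. Consider the affine map that sends $q-1$ vertices to each vertex of a $d$-simplex, and the remaining vertex to its barycenter. In each of its Tverberg partitions the last vertex stands alone, and every other part takes one vertex from each cluster. Hence
\begin{equation}\label{eq:upper}
T(d,q)\leq ((q-1)!)^d .
\end{equation}
Sierksma conjectured in 1979 that no affine map has fewer Tverberg partitions \cite{Sie79}. For prime powers the same question is asked of continuous maps. We refer to \cite{BS18} for a survey.

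\subsection{Lower bounds}

In \cite{VZ93}, Vu\v{c}i\'c and \v{Z}ivaljevi\'c showed that for a prime $p$
\begin{equation}\label{eq:VZ}
T(d,p)\geq \frac{1}{(p-1)!}\Big(\frac p2\Big)^{N/2}.
\end{equation}
In \cite{Hel07}, Hell extended their method to prime powers $q=p^k$, and obtained
\begin{equation}\label{eq:Hell}
T(d,q)\geq \frac{1}{(q-1)!}\Big(\frac q{k+1}\Big)^{\lceil N/2\rceil}.
\end{equation}
He also proved the bound $(q-d)!$ for points in general position and any $q\geq d$ \cite{Hel08}. To our knowledge, the exponent $N/2$ has not been improved since.

For large $q$, the estimates \eqref{eq:VZ} and \eqref{eq:Hell} are about $((q-1)!)^{(d-1)/2}$, roughly the square root of \eqref{eq:upper}. They therefore leave open the leading term of $\log T(d,q)$. In this paper we determine it.

\subsection{Addition chains}

Our bound depends on the following classical notion.

\begin{definition}
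An \emph{addition chain} of length $\ell$ for $p$ is a sequence of integers $1=s_0<s_1<\dots<s_\ell=p$ in which every term after the first is the sum of two earlier terms, possibly equal. We write $\ell(p)$ for the least length of such a chain. For a prime power $q=p^k$ we set
\[
\lambda(q)=\begin{cases}2\ell(p)&\text{if $k=1$,}\\ 8\ell(p)&\text{if $k>1$.}\end{cases}
\]
\end{definition}

The binary expansion of $p$ gives $\ell(p)\leq 2\log_2p$, and in fact $\ell(p)\sim\log_2p$ \cite{Bra39}.

\begin{theorem}\label{thm:main}
If $q$ is a prime power, $d\geq1$ and $N=(q-1)(d+1)$, then
\[
T(d,q)\geq\frac{1}{(q-1)!}\Big(\frac{q}{\lambda(q)}\Big)^{N}.
\]
\end{theorem}

\begin{corollary}\label{cor:exponent}
For every prime power $q$ and every $d\geq 1$,
\[
\lambda(q)^{-N}((q-1)!)^d\leq T(d,q)\leq((q-1)!)^d .
\]
In particular, as $q\to\infty$ through prime powers, and uniformly in $d$,
\[
\log T(d,q)=\Big(1-O\Big(\frac{\log\log q}{\log q}\Big)\Big)\,d\,\log (q-1)!.
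\]
The same estimates hold for the minimum over affine maps.
\end{corollary}

On the scale of Theorem \ref{thm:main}, Sierksma's number corresponds to a base of about $q/e$, while the earlier bounds have a base smaller than $\sqrt q$. For the powers of a fixed prime our base is optimal up to a constant factor, and for $q=2^k$ it is at least $q/8$. For a prime $p$ we improve \eqref{eq:VZ} whenever $p>2\ell(p)^2$, which holds for $p=257$ and for all large primes.

We do not prove Sierksma's exact value, and for small $q$ the earlier bounds remain better. When the number of parts is not a prime power, we obtain the same exponent only after enlarging the simplex by a factor $1+o(1)$ (Corollary \ref{cor:allr}).

\subsection{Words and resolutions}\label{ss:idea}

Let $G=(\Z/p)^k$. A partition of $N+1$ vertices into parts indexed by $G$ is a word of length $N+1$ in the alphabet $G$. These words are the facets of the join $E_N=G^{*(N+1)}$. Let $W$ be the quotient of the regular representation $\R^G$ by the constant functions. We deduce Theorem \ref{thm:main} from the following counting version of the Borsuk--Ulam theorem.

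\begin{theorem}\label{thm:zeros}
Let $q=|G|$, $m\geq1$ and $N=m(q-1)$. For every continuous $G$-equivariant map $F\colon E_N\to W^{\oplus m}$, at least $q\,(q/\lambda(q))^N$ closed facets of $E_N$ contain a zero of $F$.
\end{theorem}

Our reading of Sierksma's number is suggested by the work of Cantero-Mor\'an and Medina-Mardones on power operations \cite{CM24}. They record a $p$-tuple of faces of a simplex by a word in $\Z/p$, and find the words that contribute to an operation by comparing resolutions of $\Z/p$ at the chain level. In particular, they give an explicit map from the bar resolution to the minimal one \cite[\S6.3]{CM24}. In degree $m(p-1)$ it yields a cochain supported on the words $(w_0,\dots,w_{m(p-1)})$ in which each of the overlapping blocks
\begin{equation}\label{eq:blocks}
\big(w_{(j-1)(p-1)},\dots,w_{j(p-1)}\big),\qquad 1\leq j\leq m,
\end{equation}
has no repeated letter. For $m=d+1$ these words define exactly $((p-1)!)^d$ partitions, namely the colorful partitions of Bukh, Loh and Nivasch \cite{BLN17}.

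Sierksma's number thus measures the support of a comparison map between two resolutions. A lower bound calls for a comparison in the opposite direction. We send the generators of the minimal complex to explicit cycles of words, with only $(2\ell(p))^N$ terms in degree $N$. The sphere used in \cite{VZ93} has $(2p)^{N/2}$ orbits of facets. Once it is replaced by our cycles, the proof ends with the averaging argument of that paper.

The algebraic tools are classical: the shuffle product, and divided powers as used by Cartan \cite{Car55} and Tate \cite{Tat57}. In degree three, layered triangulations of lens spaces \cite{JR06} are an earlier instance of a homology class of $\Z/p$ being carried by a logarithmic number of simplices.

\subsection{Necklaces}

Consider $m$ atomless probability measures on $[0,1]$ and $q$ thieves, and let $N=m(q-1)$. Call a word $(w_0,\dots,w_N)$ in the set of thieves \emph{fair} if $[0,1]$ can be cut into $N+1$ consecutive intervals, possibly degenerate, so that giving the $i$th interval to $w_i$ leaves every thief with $1/q$ of every measure. Alon proved that a fair word exists \cite{Alo87}. Square-root bounds for the number of fair splittings appear in \cite{VZ93,Hel07}.

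\begin{theorem}\label{thm:necklace}
If $q$ is a prime power, there are at least $q\,(q/\lambda(q))^N$ fair words. For some measures there are exactly $q\,((q-1)!)^m$.
\end{theorem}

So the least number of fair words is $((q-1)!)^{(1+o(1))m}$ as $q\to\infty$ through prime powers.

\subsection{Outline}

Section \ref{s:preliminaries} fixes conventions for the bar complex, the complex of words and Euler classes. The proof of Theorem \ref{thm:zeros} then takes three steps.

First, in Section \ref{s:cycles} we turn an addition chain into a $2$-cycle. Its divided powers give sparse cycles that detect the Euler class of $W^{\oplus m}$.

Second, in Section \ref{s:words} we move these cycles to the complex of words, at the cost of a factor $2^N$.

Third, in Section \ref{s:counting} we average over their translates and derive the theorems above.

Section \ref{s:formulas} lists the resulting words explicitly for an odd prime.

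\section{Preliminaries}\label{s:preliminaries}

From now on $p$ is a prime, $q=p^k$, and $G=(\Z/p)^k$ is written additively. Homology and cohomology have coefficients in $\F_p$.

\begin{notation}
All our chain complexes have a preferred basis. We write $\size z$ for the number of basis elements with non-zero coefficient in a chain $z$. The basis element of $\F_p[G]$ that corresponds to $g\in G$ is denoted $\gen g$.
\end{notation}

\subsection{The bar complex}

The facts in this subsection can be found in \cite[Chapters I and V]{Bro82}. Let $R$ be $\Z$ or $\F_p$. The complex $C_*(\EG;R)$ is generated in degree $n$ by the tuples $(g_0,\dots,g_n)\in G^{n+1}$, modulo those with two equal consecutive entries. Its differential is
\[
\partial(g_0,\dots,g_n)=\sum_{i=0}^n(-1)^i(g_0,\dots,\hat g_i,\dots,g_n).
\]
It is a free resolution of $R$ over $R[G]$. Its coinvariants form the normalized \emph{bar complex} $B_*(G;R)$. The class of $(0,a_1,a_1+a_2,\dots,a_1+\dots+a_n)$ is denoted $[a_1|\dots|a_n]$. These symbols vanish if some entry is zero, and the remaining ones form a basis. In degree two,
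\[
\partial[b|c]=[b]+[c]-[b+c].
\]

The \emph{shuffle product} $[a_1|\dots|a_n]*[a'_1|\dots|a'_{n'}]$ is the sum of all interleavings of the two sequences, each with the sign of the corresponding permutation. It is associative and graded commutative. Since $G$ is abelian, it satisfies the Leibniz rule. If $z_i$ has degree $n_i$, then
\begin{equation}\label{eq:shuffle}
\size{z_1*\dots*z_h}\leq\binom{n_1+\dots+n_h}{n_1,\dots,n_h}\size{z_1}\cdots\size{z_h}.
\end{equation}
If $z_1,\dots,z_k$ are cycles of the $k$ factors of $G$, the shuffle product of their images in $B_*(G;R)$ represents the cross product of their classes.

\subsection{The complex of words}

The simplicial complex $E_N$ has vertices $(i,g)$ with $0\leq i\leq N$ and $g\in G$. Its simplices are the sets of vertices with distinct first coordinates, oriented by increasing first coordinate. The facet $\{(i,w_i)\}_i$ is identified with the word $w\in G^{N+1}$, so that
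\[
C_N(E_N;\F_p)=\F_p[G]^{\ot(N+1)} .
\]
The $i$th face map applies the augmentation $\F_p[G]\to\F_p$ to the $i$th factor.

The group $G$ acts freely on $E_N$ by translating all letters, and it preserves the orientations. The union $E=\bigcup_NE_N$ is contractible. Hence $C_*(E;\F_p)$ is another free resolution of $\F_p$, and its coinvariants are the cellular chains of the classifying space $E/G$.

\subsection{Euler classes}

A real representation $V$ of $G$ of dimension $N$ determines a vector bundle over $E/G$, which is orientable if $p$ is odd. We write $e(V)\in H^N(G)$ for its mod $p$ Euler class. For $p=2$ this is the top Stiefel--Whitney class. The Euler class is natural, is multiplicative under direct sums, and vanishes for a bundle with a nowhere zero section \cite{MS74}.

Each group $H^n(\Z/p)$ is one-dimensional. By the K\"unneth theorem, $H^N(G)$ is the direct sum of the lines $H^{n_1}(\Z/p)\ot\dots\ot H^{n_k}(\Z/p)$ with $\sum n_i=N$. The non-vanishing of $e(W^{\oplus m})$ is well known (see \cite{Sar00}). We need to know one component in which it is non-zero.

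\begin{lemma}\label{lemma:euler}
Let $n_i=m(p-1)p^{k-i}$ for $1\leq i\leq k$. The component of $e(W^{\oplus m})$ in $H^{n_1}(\Z/p)\ot\dots\ot H^{n_k}(\Z/p)$ is non-zero.
\end{lemma}

\begin{proof}
Suppose that $p$ is odd. Let $x_i\in H^2(G)$ be the first Chern class of the $i$th coordinate character. These classes generate a polynomial subalgebra of $H^*(G)$, and the first Chern class identifies the characters of $G$ with the linear forms in $x_1,\dots,x_k$. The representation $W$ is a sum of complex lines, one for each pair $\{\chi,\chi^{-1}\}$ of non-trivial characters. So $e(W)$ is a product of linear forms, one from each pair $\{L,-L\}$ of non-zero forms.

Exactly $(p-1)p^{k-i}$ forms have $x_i$ as their first variable with non-zero coefficient. The lexicographically leading monomial of $e(W)^m$ is therefore $\prod_i x_i^{n_i/2}$. Distinct monomials lie in distinct K\"unneth components, which proves the claim.

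If $p=2$, use real characters and first Stiefel--Whitney classes $x_i\in H^1(G)$. Then $e(W)$ is the product of all non-zero linear forms, and the leading monomial of $e(W)^m$ is $\prod_ix_i^{n_i}$.
\end{proof}

\section{Sparse cycles in the bar complex}\label{s:cycles}

In the first two parts of this section we work in $B_*(\Z/p;\Z)$, which is torsion-free. In the third part we reduce modulo $p$ and pass to $G$.

\subsection{From an addition chain to a two-dimensional cycle}

Fix an addition chain $s_0,\dots,s_\ell$ for $p$ with $\ell=\ell(p)$. For each $i\geq 1$ fix indices $i',i''<i$ with $s_i=s_{i'}+s_{i''}$.

\begin{construction}\label{cons:v}
Let $v_i=[s_{i'}|s_{i''}]$ for $1\leq i\leq\ell$. Define $2$-chains recursively by
\[
u_0=0,\qquad u_i=u_{i'}+u_{i''}+v_i ,
\]
and put $v=u_\ell$. The recursion expresses $v$ as
\[
v=\mu_1v_1+\dots+\mu_\ell v_\ell
\]
with integers $\mu_i$, and $\mu_\ell=1$.
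\end{construction}

For $b\in\Z/p$ let $\bar b\in\{0,\dots,p-1\}$ be its representative. The \emph{carry}
\[
\kappa[b|c]=\frac{\bar b+\bar c-\overline{b+c}}{p}
\]
is an integral $2$-cochain, symmetric in $b$ and $c$. It is a cocycle, because $p\kappa$ is a coboundary.

\begin{lemma}\label{lemma:v}
We have $\partial v=p[1]$ and $\kappa(v)=1$.
\end{lemma}

\begin{proof}
Since $\partial v_i=[s_{i'}]+[s_{i''}]-[s_i]$, induction gives $\partial u_i=s_i[1]-[s_i]$. For $i=\ell$ the last term is $[0]=0$. The second claim holds because $\kappa(v_i)=0$ for $i<\ell$ and $\kappa(v_\ell)=1$.
\end{proof}

\begin{example}\label{ex:v}
For $p=3$ the chain $1,2,3$ gives $v=[1|1]+[2|1]$. For $p=5$ the chain $1,2,4,5$ gives $v=2[1|1]+[2|2]+[4|1]$. For $p=257$, eight doublings and one further addition give
\[
v=\sum_{i=0}^{7}2^{7-i}\,[2^i|2^i]+[256|1].
\]
This has $9$ terms, while the usual representative $\sum_c[c|1]$ has $256$.
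\end{example}

\subsection{Divided powers}

Write $[b|c]^{(j)}$ for the symbol $[b|c|b|c|\dots|b|c]$ of degree $2j$. Powers without parentheses are taken with respect to the shuffle product. The next identity goes back to \cite{Car55}.

\begin{lemma}\label{lemma:divided}
For all $j\geq0$ we have $[b|c]^j=j!\,[b|c]^{(j)}$.
\end{lemma}

\begin{proof}
It suffices to show that $[b|c]*[b|c]^{(j)}=(j+1)[b|c]^{(j+1)}$. We may treat $b$ and $c$ as distinct formal letters and substitute their values afterwards.

Suppose that a shuffle produces a word with two equal adjacent letters. These come from different factors, since both factors alternate. Exchanging the origins of the first such pair gives another shuffle with the same word and the opposite sign. So these terms cancel.

Every other shuffle produces $[b|c]^{(j+1)}$. The letters of the first factor then occupy an odd position $h$ and an even position $h'>h$. If $h'>h+1$, the letter $c$ in position $h+1$ would be the $h$th letter of the second factor, which is $b$. Hence $h'=h+1$. There are $j+1$ such shuffles, and all of them are even.
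\end{proof}

The chains $v_i$ have even degree, so they commute. By the multinomial theorem and Lemma \ref{lemma:divided}, the integral chain
\begin{equation}\label{eq:gamma}
\gamma_j=\sum_{j_1+\dots+j_\ell=j}\mu_1^{j_1}\cdots\mu_\ell^{j_\ell}\;v_1^{(j_1)}*\dots*v_\ell^{(j_\ell)}
\end{equation}
satisfies $j!\,\gamma_j=v^j$.

\begin{proposition}\label{prop:gamma}
For every $j\geq1$:
\begin{enumerate}
\item $\size{\gamma_j}\leq\ell^{2j}$,
\item $\partial\gamma_j=p\,[1]*\gamma_{j-1}$,
\item the $j$th cup power of $\kappa$ takes the value $1$ on $\gamma_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:shuffle} and \eqref{eq:gamma},
\[
\size{\gamma_j}\leq\sum_{j_1+\dots+j_\ell=j}\binom{2j}{2j_1,\dots,2j_\ell}\leq\ell^{2j}.
\]

The Leibniz rule and Lemma \ref{lemma:v} give $\partial(v^j)=jp\,[1]*v^{j-1}$. Dividing by $j!$ yields the second claim.

For the third, define an operator $D$ of degree $-2$ by
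\[
D[a_1|\dots|a_n]=\kappa[a_1|a_2]\,[a_3|\dots|a_n],
\]
with $D=0$ in degrees $0$ and $1$. The value of the $j$th cup power of $\kappa$ on a chain of degree $2j$ is its image under $D^j$.

We claim that $D(y*y')=Dy*y'+y*Dy'$. It is enough to check this for two symbols $y$ and $y'$. The shuffles whose first two entries come from $y$ contribute $Dy*y'$. Those whose first two entries come from $y'$ contribute $y*Dy'$, because moving two entries past $y$ is an even permutation. The remaining shuffles are paired by exchanging their first two entries. This reverses the sign and preserves the value of $\kappa$, so they cancel.

Since $Dv=1$ by Lemma \ref{lemma:v}, we get $D(v^j)=jv^{j-1}$. Hence $D\gamma_j=\gamma_{j-1}$, and $D^j\gamma_j=1$.
\end{proof}

\begin{corollary}\label{cor:cyclic}
Let $n\geq1$, with $n$ even if $p$ is odd. There is a cycle $z_n\in B_n(\Z/p;\F_p)$ that generates $H_n(\Z/p)$ and satisfies $\size{z_n}\leq\ell(p)^n$.
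\end{corollary}

\begin{proof}
For $p$ odd, take the reduction of $\gamma_{n/2}$. By Proposition \ref{prop:gamma} it is a cycle of the required size on which a cocycle takes the value $1$. For $p=2$, the group $B_n(\Z/2;\F_2)$ is spanned by $[1|\dots|1]$, which must therefore represent the generator of $H_n(\Z/2)$.
\end{proof}

\subsection{Elementary abelian groups}

A shuffle product of $k$ chains of total degree $N$ may multiply the number of terms by almost $k^N$. The degrees in Lemma \ref{lemma:euler} decrease geometrically, and this makes the loss independent of $k$.

\begin{proposition}\label{prop:barcycle}
Let $m\geq1$ and $N=m(q-1)$. There is a cycle $z\in B_N(G;\F_p)$ such that
\[
\langle e(W^{\oplus m}),z\rangle\neq0\qquad\text{and}\qquad\size z\leq(\lambda(q)/2)^N .
\]
\end{proposition}

\begin{proof}
Let $n_i=m(p-1)p^{k-i}$. These numbers add up to $N$, and they are even if $p$ is odd. Place the cycle $z_{n_i}$ of Corollary \ref{cor:cyclic} in the $i$th factor of $G$, and set $z=z_{n_1}*\dots*z_{n_k}$. This cycle pairs non-trivially with the K\"unneth component of multidegree $(n_1,\dots,n_k)$ and trivially with all the others. The first claim now follows from Lemma \ref{lemma:euler}.

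If $k=1$, then $\size z\leq\ell(p)^N$ as required. If $k>1$, by \eqref{eq:shuffle} it suffices to show that $\binom{N}{n_1,\dots,n_k}\leq4^N$. The multinomial theorem gives
\[
\binom{N}{n_1,\dots,n_k}\prod_{i=1}^k2^{-in_i}\leq\Big(\sum_{i=1}^k2^{-i}\Big)^N\leq1 ,
\]
and we have
\[
\sum_{i=1}^kin_i=\sum_{h=1}^k\sum_{i=h}^kn_i=\sum_{h=1}^km\,(p^{k-h+1}-1)\leq\sum_{h=1}^k\frac{N}{p^{h-1}}\leq2N.\qedhere
\]
\end{proof}

\section{From the bar complex to the complex of words}\label{s:words}

Barycentric subdivision would carry a bar cycle of degree $N$ to $E_N/G$ at the cost of a factor $(N+1)!$, which is too large for us. In this section we use a map that costs only $2^N$. It is built from the standard cocycles representing the powers of the Berstein class (see \cite{DR09}).

\begin{construction}\label{cons:phi}
For $(g_0,\dots,g_n)\in G^{n+1}$ let
\[
\beta(g_0,\dots,g_n)=(\gen{g_0}-\gen{g_1})\ot\dots\ot(\gen{g_{n-1}}-\gen{g_n})\in\F_p[G]^{\ot n},
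\]
with $\beta(g_0)=1$. Define
\[
\varphi(g_0,\dots,g_n)=\beta(g_0,\dots,g_n)\ot\gen{g_n}\in C_n(E_n;\F_p).
\]
Both expressions vanish if two consecutive entries agree.
\end{construction}

\begin{lemma}\label{lemma:phi}
The map $\varphi\colon C_*(\EG;\F_p)\to C_*(E;\F_p)$ is an equivariant chain map that preserves the augmentations.
\end{lemma}

\begin{proof}
Only the compatibility with the differentials needs an argument. The augmentation kills each of the first $n$ factors of $\varphi(g_0,\dots,g_n)$, so $\partial\varphi=(-1)^n\beta$ in degree $n\geq1$. We prove by induction that $\varphi\partial=(-1)^n\beta$ as well. For $n=1$ both sides equal $\gen{g_1}-\gen{g_0}$.

Let $n\geq2$. The identity in degree $n-1$, together with $\partial^2=0$, shows that $\beta\partial=0$ in degree $n$. That is,
\[
\sum_{i=0}^{n-1}(-1)^i\beta(g_0,\dots,\hat g_i,\dots,g_n)=-(-1)^n\beta(g_0,\dots,g_{n-1}).
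\]
The faces with $i<n$ end in $g_n$, and the last face ends in $g_{n-1}$. Therefore
\begin{align*}
\varphi\partial(g_0,\dots,g_n)&=(-1)^n\beta(g_0,\dots,g_{n-1})\ot(\gen{g_{n-1}}-\gen{g_n})\\
&=(-1)^n\beta(g_0,\dots,g_n).\qedhere
\end{align*}
\end{proof}

\begin{proposition}\label{prop:wordcycle}
Let $m\geq1$ and $N=m(q-1)$. There is a cellular $N$-cycle $\zeta$ of $E_N/G$, with coefficients in $\F_p$, such that
\[
\langle e(W^{\oplus m}),\zeta\rangle\neq0\qquad\text{and}\qquad\size\zeta\leq\lambda(q)^N .
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:phi}, $\varphi$ is a map of free resolutions. On coinvariants it therefore induces the canonical identification of the homology of $B_*(G;\F_p)$ with that of $E/G$. Let $\zeta$ be the image of the cycle $z$ of Proposition \ref{prop:barcycle}. It lies in $E_N/G$, and each term of $z$ contributes at most $2^N$ terms to it.
\end{proof}

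\section{Counting}\label{s:counting}

In this section we prove the results stated in the introduction. The averaging argument in the first part is that of \cite{VZ93}, with a cycle in place of a sphere. The test maps in the other two parts are the usual ones.

\subsection{Zeros of equivariant maps}

\begin{lemma}\label{lemma:average}
Let $V$ be a real representation of $G$ of dimension $N$, and let $\zeta$ be a cellular $N$-cycle of $E_N/G$ with $\langle e(V),\zeta\rangle\neq0$. For every continuous equivariant map $F\colon E_N\to V$, at least $q^{N+1}/\size\zeta$ closed facets contain a zero of $F$.
\end{lemma}

\begin{proof}
Let $S\subset G^{N+1}$ be the set of words whose orbits appear in $\zeta$, so that $|S|=q\size\zeta$. Let $K\subset E_N$ be the union of the corresponding closed facets. Every continuous equivariant map $K\to V$ has a zero. Otherwise it would define a nowhere zero section of the bundle associated with $V$ over $K/G$. Then $e(V)$ would restrict to zero on $K/G$, which carries $\zeta$.

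Let $Z$ be the set of words whose closed facets contain a zero of $F$. Each $t\in G^{N+1}$ defines an automorphism $(i,g)\mapsto(i,g+t_i)$ of $E_N$, which is equivariant because $G$ is abelian. Composing $F$ with it and restricting to $K$, we see that $S+t$ meets $Z$. Both sets are invariant under the free action of $G$, so they have at least $q$ words in common. Summing over $t$ gives
\[
|S|\,|Z|=\sum_{t\in G^{N+1}}|(S+t)\cap Z|\geq q^{N+2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Apply Lemma \ref{lemma:average} to the cycle of Proposition \ref{prop:wordcycle}.
\end{proof}

\subsection{Tverberg partitions}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $f\colon\Delta^N\to\R^d$ be continuous, and let $e_0,\dots,e_N$ be the vertices of $\Delta^N$. Consider the point of the facet $w$ of $E_N$ with barycentric coordinates $\tau_0,\dots,\tau_N$. For $g\in G$ put
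\[
\sigma_g=\sum_{w_i=g}\tau_i,\qquad y_g=\frac1{\sigma_g}\sum_{w_i=g}\tau_ie_i,\qquad F_g=\big(\sigma_g,\sigma_gf(y_g)\big)\in\R^{d+1},
\]
where $F_g=0$ if $\sigma_g=0$. Since $f$ is bounded, the family $(F_g)_{g\in G}$ is a continuous function on $E_N$. Taking it modulo constant families gives an equivariant map $F\colon E_N\to W^{\oplus(d+1)}$.

At a zero of $F$ all the $\sigma_g$ equal $1/q$ and all the points $f(y_g)$ coincide. If this zero lies in the closed facet $w$, the sets $\{i: w_i=g\}$ form a Tverberg partition of $f$. By Theorem \ref{thm:zeros} there are at least $q\,(q/\lambda(q))^N$ such words. Each partition arises from at most $q!$ of them.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exponent}]
The upper bound is \eqref{eq:upper}, and it is given by an affine map. The lower bound follows from Theorem \ref{thm:main} and $q^N\geq((q-1)!)^{d+1}$. Finally, $N\leq2d(q-1)$ and $\lambda(q)\leq16\log_2q$, so that
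\[
\frac{N\log\lambda(q)}{d\log(q-1)!}\leq\frac{2(q-1)\log(16\log_2q)}{\log(q-1)!}=O\Big(\frac{\log\log q}{\log q}\Big).\qedhere
\]
\end{proof}

For an arbitrary number of parts we have the following weaker statement.

\begin{corollary}\label{cor:allr}
Let $r\geq2$ be an integer and let $p$ be the least prime with $p\geq r$. Put $N=(p-1)(d+1)$, which is $(1+o(1))(r-1)(d+1)$. Every continuous map $\Delta^N\to\R^d$ has at least $((r-1)!)^{(1-o(1))d}$ Tverberg partitions into $r$ parts. Both error terms tend to zero as $r\to\infty$, uniformly in $d\geq1$.
\end{corollary}

\begin{proof}
By the prime number theorem, $p-r=o(r)$. Merging the $p-r+1$ smallest parts of a Tverberg partition into $p$ parts gives one into $r$ parts. The merged part has at most $(p-r+1)(d+1)$ vertices, since the average part has at most $d+1$. So each partition into $r$ parts is obtained at most $r\,p^{(p-r+1)(d+1)}$ times. The logarithm of this number is $o(dr\log r)$, and the claim follows from Corollary \ref{cor:exponent}.
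\end{proof}

\subsection{Fair splittings}

\begin{proof}[Proof of Theorem \ref{thm:necklace}]
Index the thieves by $G$. A point of the facet $w$ with barycentric coordinates $\tau_0,\dots,\tau_N$ cuts $[0,1]$ into consecutive intervals of these lengths, and gives the $i$th interval to $w_i$. Let $F_g\in\R^m$ list the measures of the share of $g$. These functions are continuous because the measures have no atoms. Modulo constant families they define an equivariant map $E_N\to W^{\oplus m}$. A closed facet contains a zero of this map exactly when its word is fair, so the lower bound follows from Theorem \ref{thm:zeros}.

Now take the uniform measures on $m$ disjoint closed intervals. A fair splitting needs $q-1$ cuts in the interior of each of them, and this uses all the cuts. Hence a word is fair exactly when the blocks \eqref{eq:blocks}, with $q$ in place of $p$, have no repeated letter. There are $q\,((q-1)!)^m$ such words.
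\end{proof}

\begin{remark}
Applied to this last example, Lemma \ref{lemma:average} shows that every cycle of $E_N/G$ that detects $e(W^{\oplus m})$ has at least $q^N/((q-1)!)^m=(e-o(1))^N$ terms. So the base $\lambda(q)$ in Proposition \ref{prop:wordcycle} is optimal up to a factor $O(\log p)$.
\end{remark}

\begin{question}
Can $\lambda(q)$ be replaced in Proposition \ref{prop:wordcycle} by a constant that does not depend on $p$?
\end{question}

\section{Explicit formulae}\label{s:formulas}

Let $q=p$ be an odd prime and let $N=m(p-1)$. Fix an addition chain with its decompositions $s_i=s_{i'}+s_{i''}$, and let $\mu_1,\dots,\mu_\ell$ be the integers of Construction \ref{cons:v}. Expanding \eqref{eq:gamma} and Construction \ref{cons:phi}, we find that $\zeta$ has one summand for each pair $(\pi,\epsilon)$, where
\begin{enumerate}
\item $\pi\colon\{1,\dots,N\}\to\{1,\dots,\ell\}$ is a function whose fibers all have even size,
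\item $\epsilon=(\epsilon_0,\dots,\epsilon_{N-1})$ is a sequence of zeros and ones.
\end{enumerate}
For each $i$, run through the fiber $\pi^{-1}(i)$ in increasing order and give $a_h$ the values $s_{i'},s_{i''},s_{i'},s_{i''},\dots$ in turn. Let $g_h=a_1+\dots+a_h\in\Z/p$, with $g_0=0$. The summand indexed by $(\pi,\epsilon)$ is the orbit of the word
\[
w(\pi,\epsilon)=(g_{\epsilon_0},\,g_{1+\epsilon_1},\,\dots,\,g_{N-1+\epsilon_{N-1}},\,g_N),
\]
and its coefficient is
\[
(-1)^{\operatorname{inv}(\pi)+\epsilon_0+\dots+\epsilon_{N-1}}\prod_{i=1}^\ell\mu_i^{|\pi^{-1}(i)|/2}.
\]
Here $\operatorname{inv}(\pi)$ counts the pairs $h<h'$ with $\pi(h)>\pi(h')$.

For $m=d+1$, the proofs in Section \ref{s:counting} give a Tverberg theorem with prescribed candidates. For every continuous map $\Delta^N\to\R^d$ and every $t\in(\Z/p)^{N+1}$, one of the words $t+w(\pi,\epsilon)$ defines a Tverberg partition.

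\begin{example}
Let $p=3$ and $m=1$, with $v=[1|1]+[2|1]$ as in Example \ref{ex:v}. The two constant functions $\pi$ give $(g_0,g_1,g_2)=(0,1,2)$ and $(0,2,0)$. Omitting commas in words,
\[
\zeta=(012-022-112+122)+(020-000-220+200).
\]
Translating each word so that it starts with $0$, and reducing the coefficients modulo $3$, we obtain
\[
\zeta=012-022+001-011+020-000 .
\]
Exactly one of these words has no repeated letter. So $\zeta$ meets the family \eqref{eq:blocks} in a single orbit.
\end{example}

\begin{example}
Let $p=2^{16}+1$. Sixteen doublings and one further addition form a chain of length $17$, so $\zeta$ has at most $34^N$ terms. Theorem \ref{thm:main} gives
\[
(p-1)!\;T(d,p)\geq1927^N,
\]
whereas the base provided by \eqref{eq:VZ} is smaller than $182$.
\end{example}

\end{document}
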